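\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\f}{\mathfrak f}
\newcommand{\q}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gd}{\mathfrak d}
\newcommand{\gF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Counting Quartic Extensions with given Quadratic Resolvent}
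\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be a number field and $K_2$ a quadratic \'etale $k$-algebra. We prove an asymptotic formula, with an explicit constant, for the number of $A_4$- or $S_4$-quartic extensions of $k$ with quadratic resolvent $K_2$, ordered by discriminant. For split $K_2$ this is Malle's conjecture for $A_4$, which completes that conjecture in degree at most $4$ over every number field. The main step is to show that the $2$-torsion in the class groups of the cubic extensions with resolvent $K_2$ is bounded on average. We do this by counting points on a family of conics.
\end{abstract}

\section{Introduction and Statement of Results}

\subsection{Introduction}

Fix a number field $k$ and an algebra $K_2=k[x]/(x^2-D)$ with $D\in k^*$; the case $K_2=k\times k$ is allowed. Let $\FF(K_2)$ be the set of cubic extensions of $k$ with quadratic resolvent $K_2$, and let $\mathcal Q(K_2)$ be the set of quartic extensions whose cubic resolvent lies in $\FF(K_2)$, both up to $k$-isomorphism. The members of $\mathcal Q(K_2)$ have Galois group $A_4$ if $K_2$ is split, and $S_4$ otherwise.

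A cubic or quartic \'etale algebra $L$ with quadratic resolvent $K_2$ has discriminant $\gd(L/k)=\gd(K_2/k)\f(L)^2$ for an integral ideal $\f(L)$, and the same holds locally. Ordering by discriminant therefore amounts to ordering by the absolute norm $\N\f(L)$.

Cohen and Morra \cite{CM} counted $\FF(K_2)$, and compared their formula with Cohen's count of the quartic fields with one fixed cubic resolvent $K$ \cite{Coh}. To count $\mathcal Q(K_2)$ one must sum the second result over the fields of the first. The difficulty is that every dyadic range of $\N\f(K)$ contributes to the main term, while the error for a given $K$ carries a factor $|Cl(K)[2]|$.

For split $K_2$ the problem is the case $A_4$ of Malle's conjecture \cite{Ma}. The other transitive groups of degree at most $4$ are known over all number fields \cite{Wr,DW,CDO,BSW}. Over $\Q$, where $X^{1/2}\log X$ is predicted, Loughran and Paterson \cite{LP} proved a lower bound of that order, and \cite{BST} gives the upper bound $O(X^{0.779})$. The count over a general number field is recorded as open in \cite{DNTW}. We have not been able to consult the recent preprint \cite{Xi}, whose title announces the density of $A_4$-quartic fields. We therefore claim no priority for $A_4$ over $\Q$, and cannot compare methods. For the other pairs $(k,K_2)$ we know of no earlier asymptotic formula.

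When $K_2$ is a field, the problem is the twisted Malle conjecture \cite{Al} for the nonabelian normal subgroup $A_4$ of $S_4$. Abelian normal subgroups are treated in \cite{AO}.

Several of our tools are borrowed. Small representatives of $2$-torsion classes are used as in \cite{BST}. The bound for a single conic follows \cite{HB,BHB}, the idea of summing such bounds with a sieve appears in \cite{BS}, and the sieve argument is that of Erd\H os and Shiu \cite{Sh}. The unbalanced pure cubic case is related to the work of Ruth and Alp\"oge on Mordell curves \cite{Alp}.

\subsection{Statement of Results}

Let $E=k[x]/(x^2+3D)$ be the mirror algebra of $K_2$. Put $\nu=1$ if $E$ is a field and $\nu=2$ if $E=k\times k$. Let $\kappa_k$ be the residue of $\zeta_k$ at $1$, and let $\kappa_E=\lim_{s\to1}(s-1)^\nu\zeta_E(s)$.

For each place $v$ of $k$ let $\Sigma_v$ be a nonempty set of isomorphism classes of quartic \'etale $k_v$-algebras with quadratic resolvent $K_2\otimes k_v$. We assume that $\Sigma_v$ contains all of them for almost all $v$. With $\N\f=1$ at infinite places, put
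$$m_v=\sum_{L\in\Sigma_v}\frac{2}{|\Aut(L/k_v)|\,\N\f(L)}\;.$$
Let $M(K_2/k,X)$ be the number of $L\in\mathcal Q(K_2)$ with $\N\f(L)\le X$ and $L\otimes k_v\in\Sigma_v$ for all $v$.

\begin{theorem}\label{main}
For every $\eps>0$,
$$M(K_2/k,X)=C\,X(\log X)^\nu+O\bigl(X(\log X)^{\nu-1+\eps}\bigr)\;,$$
where $C>0$ is given by the absolutely convergent product
$$C=\frac{\kappa_k\kappa_E}{2\cdot6^{\nu-1}}\prod_{v\mid\infty}m_v\prod_p\Biggl(m_p\Bigl(1-\frac1{\N p}\Bigr)\prod_{\mathfrak P\mid p}\Bigl(1-\frac1{\N\mathfrak P}\Bigr)\Biggr)\;.$$
Here $p$ runs over the primes of $k$, and $\mathfrak P$ over those of $E$.
\end{theorem}

\begin{corollary}
Malle's conjecture holds for $A_4\subset S_4$ over every number field $k$. The number of $A_4$-quartic extensions with $\N\gd(L/k)\le X$ is asymptotic to $\frac12CX^{1/2}\log X$ if $\sqrt{-3}\notin k$, and to $\frac14CX^{1/2}(\log X)^2$ if $\sqrt{-3}\in k$.
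\end{corollary}

By \cite{CM}, the number of $K\in\FF(K_2)$ with $\N\f(K)\le Y$ has order $Y(\log Y)^{\nu-1}$. The next theorem thus says that $|Cl(K)[2]|$ has bounded mean on $\FF(K_2)$.

\begin{theorem}\label{tors}
For $Y\ge2$,
$$\sum_{K\in\FF(K_2),\ \N\f(K)\le Y}|Cl(K)[2]|\ll Y(\log Y)^{\nu-1}\;.$$
\end{theorem}

\subsection{Comparison with the Cubic Case}

The Dirichlet series of $\FF(K_2)$ is a sum of Euler products indexed by a fixed finite group, and this gives a power saving in \cite{CM}. Here the corresponding group varies with the cubic resolvent. We bound its average size in Sections \ref{gal}--\ref{pure}, and show in Section \ref{dir} that its nontrivial elements then contribute only to the error term. This is why we save only a power of the logarithm. We do not determine the mean value in Theorem \ref{tors}, and no estimate is uniform in $K_2$.

\section{Galois Theory}\label{gal}

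\subsection{Notation}

Let $d=[k:\Q]$, and let a bar denote the involution of $E$. Fix a finite set $S$ of places of $k$ containing the infinite places, the primes dividing $6$ or of norm less than $8$, the primes ramified in $K_2$, and those at which $\Sigma_v$ is restricted. Take $S$ so large that the rings of $S$-integers $\OO\subset k$ and $\OO_E\subset E$ are principal ideal rings. Until Section \ref{dir}, primes, ideals and divisibility refer to $S$-integers. Fix an $\OO$-basis of $\OO_E$, the standard one if $\nu=2$.

Put $k_S=\prod_{v\in S}k_v$, with the measure giving $\OO$ covolume $1$, and put $\|x\|=\prod_{v\in S}|x|_v$ with normalized absolute values. A \emph{box of size $Z$} is a set $\{x\in k_S:|x|_v\le|t|_v\text{ for }v\in S\}$, where $\|t\|=Z$. The unit theorem gives the following facts.
\begin{itemize}
\item A box of size $Z$ contains $O(Z)$ nonzero points of $\OO$. A translate contains $O(1+Z)$ points, and if $Z\ge1$ their number is its volume times $1+O(Z^{-1/d})$. For a residue class modulo $q$, divide $Z$ and the volume by $\|q\|$.
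\item If $Z\le Y^{O(1)}$, the box contains $O(Y^\eps)$ generators of any given ideal. Its nonzero points fall into $O(Y^\eps)$ \emph{dyadic classes}, on which every $|x|_v$ is constant up to a bounded factor.
\item Every nonzero ideal has a generator $c$ with $|c|_v\gg1$ for all $v\in S$. We fix one and call it \emph{reduced}. Dividing a bounded vector by the reduced generator of its content leaves it bounded.
\end{itemize}

\subsection{Cubic Extensions and their Selmer Groups}

\begin{definition}
For $K\in\FF(K_2)$, let $\Sel(K)$ be the group of $\alpha\in K^*/K^{*2}$ such that $N_{K/k}\alpha$ is a square and $\alpha\OO_K$ is the square of an ideal. Here $\OO_K$ is the ring of $S$-integers of $K$.
\end{definition}

Inverting $S$ changes the $2$-rank of the class group by $O(1)$, and $\OO^*/\OO^{*2}$ is finite. Hence $|Cl(K)[2]|\ll|\Sel(K)|$.

\begin{lemma}\label{kummer}
For $K\in\FF(K_2)$ there are $\pi\in\OO_E$ and $\theta\in K\otimes E$ such that $f=\pi\bar\pi$ is squarefree, $\theta\bar\theta=1$, $\theta^3=\pi/\bar\pi$, and
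$$K=\{m+\mu\theta+\bar\mu\bar\theta:\ m\in k,\ \mu\in E\}\;.$$
The line $k\pi$ determines $K$, and $\N\f(K)\asymp\|f\|$. We have $f\OO_K=\gF^3$, where $\gF^2$ is the different, and $\gF^{-1}$ consists of the elements with $m\in\OO$ and $\mu\in\OO_E$.
\end{lemma}

\begin{proof}
Let $\rho$ be a primitive cube root of unity. In $K\otimes\bar k=\bar k^3$, the Galois group interchanges the lines through $(1,\rho,\rho^2)$ and $(1,\rho^2,\rho)$ according to the character of $E$. So there is an invertible Lagrange resolvent $\theta_0\in K\otimes E$ with $\theta_0^3\in E$. Take $\theta=\theta_0/\bar\theta_0$ and $\pi=\theta_0^3$. We may multiply $\pi$ by an element of $k^*E^{*3}$, and so make $f$ squarefree. At a prime of $\OO_E$, the valuation of $\theta^3$ is then $\pm1$ if the prime divides $f$, and $0$ otherwise. The remaining assertions follow locally.
\end{proof}

We divide $\FF(K_2)$ into dyadic ranges. If $\nu=1$, a range is given by $\|f\|\asymp Y$. If $\nu=2$, write $\pi=(a,b)$ with $\|a\|\le\|b\|$; a range is given by $\|a\|\asymp A$ and $\|b\|\asymp B$, where $A\le B$, and we put $Y=AB$.

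Multiplying $\pi$ by the cube of a unit, we can arrange that $\pi\in\tau^3\Omega$. Here $\Omega\subset E_S^*$ is a fixed compact set and $\tau\in E_S^*$ depends only on the range. We take $\tau\in k_S^*$ if $\nu=1$, and write $\tau=(\tau_1,\tau_2)$ if $\nu=2$. Fix one such $\pi$ for each $K$, and denote the range by $\FF_\tau$. Clearly $|\FF_\tau|\ll Y$. We shall prove that
\begin{equation}\label{goal}
\sum_{K\in\FF_\tau}|\Sel(K)|\ll Y\;.
\end{equation}
Summing over ranges gives Theorem \ref{tors}, with $\Sel(K)$ in place of $Cl(K)[2]$.

\subsection{Small Representatives}

For $g=(m,\mu)\in\OO\oplus\OO_E=\OO^3$ put $n=\mu\bar\mu$. If $\beta=m+\mu\theta+\bar\mu\bar\theta$, then $fN_{K/k}\beta=\Phi_g(\pi)$, where
$$\Phi_g(\pi)=\mu^3\pi^2+(m^3-3mn)\pi\bar\pi+\bar\mu^3\bar\pi^2\;.$$
The point of the method is that $\Phi_g$ is a \emph{quadratic} form in $\pi$. Up to a fixed unit, its discriminant is
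$$\Delta(g)=(m^2-n)^2(m^2-4n)\;.$$

Put $T=\tau\bar\tau$, so that $\|T\|^3\asymp Y$, and put $\xi=\xi(g)=(m/T,\mu/\bar\tau^2)\in k_S^3$. Then
\begin{equation}\label{scale}
\Phi_g(\tau^3\pi')=T^6\Phi_\xi(\pi')\;,\qquad\Delta(g)=T^6\Delta(\xi)\;.
\end{equation}
The form $\Phi_g$ vanishes only for $g=0$, and the same is true modulo any prime. So $\Phi_g$ is primitive when $g$ is, and the largest coefficient of $\Phi_\xi$ at $v$ has size $\asymp|\xi|_v^3$, where $|\xi|_v$ is the maximum norm. We write $r=r(g)=\prod_{v\in S}|\xi|_v$.

\begin{lemma}\label{small}
Let $K\in\FF_\tau$. Every $\alpha\in\Sel(K)$ is represented by some $f\beta$ such that $g\in\OO^3$ has squarefree content, $\xi(g)$ lies in a fixed compact set $\Omega'$, and $\Phi_g(\pi)=y^2$ with $0\ne y\in\OO$. Moreover:
\begin{enumerate}
\item If $m^2=4n$, then $\alpha=1$.
\item If $p\nmid m$ and $\ord_p(m^2-n)=1$, then $p\nmid y$.
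\item If $p\nmid m$ and $m^2=n$, then $\ord_py$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\alpha\OO_K=\ga^2$. The lattice $\ga^{-1}\gF\subset K\otimes k_S$ has covolume $\asymp Y^2/\N\ga$. The set of $w$ with $|\alpha w^2|\le|fT|$ at all places above $S$ has volume $\asymp\|fT\|^{3/2}/\N\ga$, which is of the same order. The constants are uniform, because only finitely many algebras $K\otimes k_S$ occur. By Minkowski's theorem there is a primitive $w\in\ga^{-1}\gF$ with $|\alpha w^2|\ll|fT|$ above $S$.

Put $\beta=\alpha w^2/f\in\gF^{-1}$. Since $3m=\Tr\beta$, $3\mu=\Tr(\beta\bar\theta)$ and $|\theta|\asymp|\tau/\bar\tau|$, the vector $\xi$ is bounded. If $p\nmid f$ and $p\mid g$, or if $p\mid f$ and $p^2\mid g$, then $w\in p\ga^{-1}\gF$, which is excluded. So the content is squarefree. Finally, $N_{K/k}(f\beta)=f^2\Phi_g(\pi)$ is a square.

(1) If $m\ne0$, then $t=2\mu/m$ has norm $1$, and $\beta=mx/2$ with $x=2+t\theta+\bar t\bar\theta$. One checks that $N_{K/k}x=x(x-3)^2$, so $x\in k^*K^{*2}$. If $m=n=0$, then $E$ is split and $\beta$ is a $k$-multiple of a cube root of an element of $k$, so again $\beta\in k^*K^{*2}$. In both cases $\alpha$ comes from $k^*$ and has square norm, so $\alpha=1$.

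(2), (3) The characteristic polynomial of $\beta$ is
$$X^3-3mX^2+3(m^2-n)X-y^2/f\;.$$
Let $p\nmid m$. If $p\mid f$, the valuation of $\beta$ at the prime above $p$ is odd and at least $-1$. It is not positive, so it equals $-1$, and $p\nmid y$.

If $p\nmid f$, the conjugates $\beta_i$ have even valuations, and one of them, say $\beta_1$, is a unit. Suppose that $p$ divides $y$ and $m^2-n$. Then $\beta_2$ and $\beta_3$ are both nonunits, so $p^2\mid m^2-n$, which proves (2). If $m^2=n$, then $\beta_2\beta_3=-\beta_1(\beta_2+\beta_3)$ forces $\beta_2$ and $\beta_3$ to have the same valuation. This valuation is $\ord_py$, which proves (3).
\end{proof}

\section{Conics}\label{con}

\begin{proposition}\label{balanced}
Let $\delta>0$. The bound \eqref{goal} holds if $\nu=1$, and also if $\nu=2$ and $A\ge Y^\delta$.
\end{proposition}

The pair $(K,\alpha)$ is determined by $(K,g)$. We fix $g$ and count the possible $\pi$. There are $O(Y)$ vectors $g$, so we must show that each gives $O(1)$ fields on average. We begin with the degenerate forms $\Phi_g$.

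\begin{lemma}\label{degen}
The number of pairs $(K,\alpha)$ for which $m^2=n\ne0$ is $O(Y^{5/6+\eps})$.
\end{lemma}

\begin{proof}
Here $\Phi_g$ has rank one and represents a nonzero square, so it is the square of a linear form. Its content is the cube of a squarefree ideal, hence trivial. Thus $\Phi_g(\pi)=\det(\pi_0,\pi)^2$ with $\pi_0\in\OO_E$ primitive, and \eqref{scale} gives $|\pi_0/\tau^3|_v\asymp|\xi|_v^{3/2}$.

So $y=\det(\pi_0,\pi)$ lies in a box of size $\ll Yr^{3/2}$. By Lemma \ref{small}(3), $y$ is a square times one of $O(Y^\eps)$ elements of $\OO$. It therefore takes $\ll Y^{1/2+\eps}r^{3/4}$ values. Given $y$, the vector $\pi$ is determined modulo $\OO\pi_0$, which leaves $\ll r^{-3/2}$ possibilities.

Since $r\ge\|m\|/\|T\|$, each $g$ gives $\ll Y^{3/4+\eps}\|m\|^{-3/4}$ fields. The divisor bound allows $O(Y^\eps)$ values of $\mu$ for each $m$, and $m$ runs over a box of size $\ll Y^{1/3}$. Summing over $m$ proves the lemma.
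\end{proof}

In the remaining case $\Delta(g)\ne0$. We now write the vector of Lemma \ref{small} as $cg$, with $c$ reduced and squarefree and $g$ primitive. Then $c\,\xi(g)\in\Omega'$, so $r\ll1/\|c\|$. After dividing $y$ by $c^2$, the equation becomes
\begin{equation}\label{conic}
\Phi_g(\pi)=cy^2\;.
\end{equation}
Let $N(c,g)$ be the number of $K\in\FF_\tau$ that give rise to $(c,g)$.

\begin{definition}
Put $P(g)=(m^2-n)(m^2-4n)$. If $\ord_pP(g)=1$, then $\Phi_g$ is congruent modulo $p$ to a unit times the square of a nonzero linear form. Let $\sgn_p(g)$ be the Legendre symbol of that unit. For $p\mid P(g)$ put
$$w_p=\begin{cases}1+\sgn_p(cg)&\text{if $\ord_pP(g)=1$ and $p\nmid c$,}\\1+2\ord_pP(g)&\text{otherwise,}\end{cases}$$
and set $W_c(g)=\prod_{p\mid P(g)}w_p$. Finally, put
$$\varrho_v=\frac{|\Delta(\xi)|_v}{|\xi|_v^6}\ll1\;,\qquad\Psi(\xi)=r^{-3/2}\prod_{v\in S}\log(2+1/\varrho_v)\;.$$
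\end{definition}

\begin{lemma}\label{one}
We have $N(c,g)\ll\|c\|^{-1/2+\eps}\,W_c(g)\,\Psi(\xi)$.
\end{lemma}

\begin{proof}
\emph{Primes outside $S$.} Let $j=\ord_p\Delta(g)$, and write $p$ also for a local uniformizer. Diagonalize $\Phi_g=uX^2+u'p^jZ^2$ with units $u,u'$. The pair $(X,Z)$ is primitive, because $f$ is squarefree. We cover the solutions of \eqref{conic} by lattices of index $\N p^{\,e}$, where $e=\ord_p(c\Delta)$, on which $cy^2-\Phi_g$ is divisible by $p^e$.

Suppose that $p\nmid c$ and $j\ge1$. If $u/c$ is a square, the equation reads $UV=u'p^jZ^2$. We use the $j+1$ lattices defined by $p^i\mid U$ and $p^{j-i}\mid V$. If $u/c$ is not a square, then $Z$ is a unit and $j$ is even, and we use the single lattice $p^{j/2}\mid X,y$.

So $w_p$ lattices suffice, except possibly when $\ord_pP(g)=1$ and $p\mid m^2-n$. In that case $p\nmid m$ and $j=2$, and Lemma \ref{small}(2) shows that $y$ is a unit. Then $u/c$ must be a square and only $i=0,2$ occur, so again $w_p$ lattices suffice.

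If $p\mid c$, two lattices suffice. For $j=0$, the pair $(X,Z)$ lies on one of at most two lines modulo $p$. For $j=1$, we have $p\mid X$, and $(y,Z)$ lies on one of at most two lines. For $j\ge2$, we have $p\mid X,y$, and dividing these by $p$ replaces $j$ by $j-2$.

Altogether, the solutions $(\pi,y)$ lie in $\ll\|c\|^\eps W_c(g)$ sublattices of $\OO^3$ of index $\|c\Delta(g)\|$. Comparing discriminants shows that $(cy^2-\Phi_g)/c\Delta(g)$ is unimodular on each of them.

\emph{Places in $S$.} Write $\pi=\tau^3\pi'$. A change of basis from a fixed compact set gives $\Phi_\xi(\pi')=A_1X^2+A_2Z^2$ over $k_v$, with $|A_1|_v\asymp|\xi|_v^3$ and $|A_2/A_1|_v\asymp\varrho_v$. Put $y=tT^3y'$, where $t$ is chosen so that $u=ct^2/A_1$ lies in a fixed set of representatives of $k_v^*/k_v^{*2}$. Then $X$, $Z$ and $y'$ are bounded, and $|uy'^2-X^2|_v\ll\varrho_v$.

If $u$ is not a square, this forces $|X|_v,|y'|_v\ll\varrho_v^{1/2}$. If $u$ is a square, we factor $uy'^2-X^2$ and split one factor dyadically. In both cases the solutions are covered by $O(\log(2+1/\varrho_v))$ parallelepipeds centred at $0$, each of volume $O(\varrho_v)$.

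In the coordinates $(\pi,y)$, a product of such parallelepipeds over $v\in S$ has volume
$$\ll\|T\|^6r^{3/2}\|c\|^{-1/2}\prod_v\varrho_v=R\,\|c\Delta(g)\|\;,\qquad R=r^{-9/2}\|c\|^{-3/2}\gg1\;.$$

\emph{Counting.} Fix one lattice and one such product. Three solutions with different lines $k\pi$ are distinct points of a smooth conic. Their determinant in a basis of the lattice is therefore nonzero, and it has norm $O(R)$.

Choose a prime $q$ whose norm is of the order of a large constant times $R^{1/3}$. Over $\OO_q$, the primitive zeros of a unimodular ternary form are unit multiples of $(s^2,st,t^2)$ in a suitable basis. So three solutions with the same reduction in $\mathbb P^2(\OO/q)$ have determinant divisible by $q^3$, which is impossible. There are thus at most $2(\N q+1)\ll R^{1/3}$ solutions, and the lemma follows.
\end{proof}

\begin{lemma}\label{sieve}
Let $\delta'>0$. Let $\mathcal B\subset k_S^3$ be a translate of a product of three boxes, each of size at least $Y^{\delta'}$, and suppose that $\|P(g)\|\ll Y^2$ on $\mathcal B$. Then
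$$\sum_{g\in\OO^3\cap\mathcal B,\ P(g)\ne0}W_c(g)\ll\|c\|^\eps\vol\mathcal B\;.$$
\end{lemma}

\begin{proof}
Let $h(p)\le4/\N p$ be the density of the $g$ with $p\mid P(g)$. Let $\gamma(p^e)$ be the integral of $w_p$ over the $g\in\OO_p^3$ with $\ord_pP(g)=e$. Multiplying $g$ by a quadratic nonresidue preserves $\ord_pP(g)$ and changes the sign of $\sgn_p(g)$. Therefore
$$\gamma(p)\le h(p)\quad\text{if }p\nmid c\;,\qquad\gamma(p)\le3h(p)\quad\text{if }p\mid c\;.$$
The polynomial $P$ is monic of degree $4$ in $m$, and $P=0$ has $O(\N p)$ singular points modulo $p$. So for $e\ge2$ the density of $p^e\mid P(g)$ is $O(\min(\N p^{-2},\N p^{-e/4}))$.

Let $\gamma^*$ be multiplicative with $\gamma^*(p^e)=\gamma(p^e)/(1-h(p))$, and put $\mathcal V(x)=\prod_{\N p<x}(1-h(p))$. For $0\le\sigma\le1/20$ with $\sigma\log x\le H$, these estimates give
\begin{equation}\label{rankin}
\sum_{\ga:\ p\mid\ga\Rightarrow\N p<x}\gamma^*(\ga)\N\ga^\sigma\ll_H\|c\|^\eps/\mathcal V(x)\;.
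\end{equation}

Put $z=Y^{\delta'/10}$, and order the primes by norm. Write $P(g)\OO=\ga\gb$, where $\ga$ is the longest initial product of exact prime powers with $\N\ga\le z$. Let $q$ be the first prime dividing $\gb$. The factors $w_p$ with $p\mid\gb$ have product at most $\exp(O(\log Y/\log\N q))$. By the divisor bound, this product is also $O(Y^\eps)$.

Fix $\ga$ and $x\le z$, and consider the $g$ with this $\ga$ and with $\N q\ge x$. Apply an upper bound sieve of level $z$ in each residue class modulo $\ga\prod_{p\mid\ga}p$. All moduli have norm at most $z^3$, so the relative errors in counting lattice points are $O(Y^{-\delta'/2d})$ and may be neglected. The sum of $\prod_{p\mid\ga}w_p$ over these $g$ is thus $\ll\gamma^*(\ga)\mathcal V(x)\vol\mathcal B$. There are three cases.

If $\gb=1$ or $\N q\ge z^{1/2}$, the weight of $\gb$ is bounded. We take $x=z^{1/2}$ and conclude by \eqref{rankin} with $\sigma=0$.

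If $\N q<z^{1/2}$ and $\N\ga\le z^{1/2}$, then $q^e\mid P(g)$ for some $e\ge2$ with $z^{1/2}<\N q^e\le z$. Such $g$ have density $O(z^{-1/16})$, and their contribution is negligible.

Otherwise $\N\ga>z^{1/2}$ and $z^{1/(i+1)}\le\N q<z^{1/i}$ for some integer $2\le i\ll\log Y$. Apply \eqref{rankin} with $\sigma=\min(1/20,Hi/\log z)$. The contribution is
$$\ll_H\min(e^{O(i)},Y^\eps)\,z^{-\sigma/2}\,\|c\|^\eps\vol\mathcal B\;.$$
Since $z^{-\sigma/2}=\max(z^{-1/40},e^{-Hi/2})$, the sum over $i$ is bounded once $H$ is a large enough constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
By Lemmas \ref{small}(1) and \ref{degen}, it suffices to prove $\sum N(c,g)\ll Y$. The coordinates $m,\mu_1,\mu_2$ of $g$ lie in boxes of sizes $\ll G_0,G_1,G_2$, where
$$G_0=Y^{1/3}\;,\qquad G_1G_2=G_0^2\;,\qquad G_1\ge G_0\ge G_2\ge Y^{2\delta/3}\;.$$
Indeed, all three equal $Y^{1/3}$ if $\nu=1$ (we may assume $\delta\le1/2$), while $G_1=B^{2/3}$ and $G_2=A^{2/3}$ if $\nu=2$.

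Since $\|\Delta(g)\|\ge1$, we have $\varrho_v\gg Y^{-2}$. Lemma \ref{one} and $\|c\|\ll1/r$ therefore give the crude bound
$$\sum_cN(c,g)\ll Y^\eps r^{-2}\;.$$
Let $\kappa>0$ be small in terms of $\delta$ and $|S|$.

Suppose first that $r\le Y^{-\kappa}$, and fix the $|\xi|_v$ dyadically. The coordinates of $g$ lie in boxes of sizes $\ll rG_i$, and $(m,n)\ne(0,0)$. So there are $\ll r^3Y+r^2G_0G_1$ such $g$. Their total contribution is $\ll Y^{1+\eps}(Y^{-\kappa}+1/G_2)$.

Suppose next that $r>Y^{-\kappa}$ and $|\Delta(\xi)|_v<Y^{-20\kappa}$ for some $v$. As $\Delta$ is monic of degree $6$ in $m$, there are $\ll Y^{1-3\kappa}$ such $g$. They contribute $\ll Y^{1-\kappa+\eps}$.

For the remaining $g$ we have $\|c\|\ll Y^\kappa$. Moreover, $\Psi(\xi)$ changes by a bounded factor when $\xi$ moves by $O(Y^{-40\kappa})$ at each $v\in S$. Partition the region into cells of this radius and apply Lemma \ref{sieve} to each cell. For fixed $c$ we obtain
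$$\sum_gN(c,g)\ll\|c\|^{-1/2+\eps}\,Y\int_{c^{-1}\Omega''}\Psi(\xi)\,d\xi\;,$$
where $\Omega''$ is a fixed compact set. The function $\Psi$ is locally integrable, and $\Psi(\xi/c)=\|c\|^{3/2}\Psi(\xi)$. So the right side is $\ll Y\|c\|^{-2+\eps}$, which is summable over $c$.
\end{proof}

\section{Unbalanced Pure Cubic Extensions}\label{pure}

Let $\nu=2$, so that $K=k(\theta)$ with $\theta^3=a/b$. When $A$ is very small, one of the boxes above is too short for the sieve. The next result covers this range, and so completes the proof of \eqref{goal}.

\begin{proposition}\label{unbalanced}
There is a $\delta>0$ such that \eqref{goal} holds whenever $A\le Y^\delta$.
\end{proposition}

Let $\Sel^0(K)$ consist of the classes that are squares at all places above $S$. It has bounded index in $\Sel(K)$.

\begin{lemma}\label{iso}
Every $\alpha\ne1$ in $\Sel^0(K)$ is represented by
$$a_1^2b_1x\,\frac\theta a+a_1b_1^2z\,\frac1{b\theta}\;,$$
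where $a=a_1a_2$ and $b=b_1b_2$ with $a_1,b_1$ reduced, and $x,z\in\OO$ are nonzero. For some $y\in\OO$ we have
\begin{equation}\label{mordell}
y^2=a_2b_1^2z^3+b_2a_1^2x^3\;,\qquad(a_1x,a_2b_1z)=1\;.
\end{equation}
The elements $x^*=a_1^2b_1x/(\tau_1^2\tau_2)$ and $z^*=a_1b_1^2z/(\tau_1\tau_2^2)$ of $k_S$ are bounded.
\end{lemma}

\begin{proof}
Write $\alpha\OO_K=\ga^2$. The ternary form $\Tr(\alpha w^2)$ is unimodular on $\Lambda=\ga^{-1}\gF^{-1}$, so it is isotropic outside $S$. At $v\in S$, multiplication by $\sqrt\alpha$ identifies it with the trace form, which is isotropic because $\Tr\theta^2=0$. By the Hasse--Minkowski theorem, $\Lambda$ splits off a hyperbolic plane. Hence $\Lambda$ is isometric to the lattice of binary quadratic forms over $\OO$, equipped with $u$ times the discriminant, for one of finitely many units $u$.

For each of the finitely many possibilities, fix an isometry between the trace form of $K\otimes k_S$ and this space over $k_S$. The orthogonal group is $\pm\mathrm{PGL}_2$ at each place. So, up to signs, $\sqrt\alpha\,\Lambda$ is the image of the standard lattice under the symmetric square of some $\gamma\in\mathrm{GL}_2(k_S)$, divided by $\det\gamma$. Minkowski's theorem gives a primitive $\ell\in\OO^2$ with $|\gamma\ell|_v^2\ll|\det\gamma|_v$ for all $v\in S$. Its square is a primitive isotropic vector $w\in\Lambda$ such that $\beta=\alpha w^2$ is bounded above $S$.

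The ideal $\gF^{-2}$ has basis $1,\theta/a,1/(b\theta)$, and $\Tr\beta=0$. So $\beta=x'\theta/a+z'/(b\theta)$ with $x',z'\in\OO$, where $x'/(\tau_1^2\tau_2)$ and $z'/(\tau_1\tau_2^2)$ are bounded. The element $(ab)^2N_{K/k}\beta=az'^3+bx'^3$ is a square. If $x'z'=0$, then $\alpha=1$, as in Lemma \ref{small}(1).

Since $w$ is primitive, no $p\nmid ab$ divides both $x'$ and $z'$. For $p\mid a$, the valuation of $\beta$ at the prime above $p$ is $\min(3\ord_px'-2,\,3\ord_pz'-1)$, and it lies in $\{-2,0,2\}$. So either $p\nmid x'$, or $\ord_pz'=1$ and $p^2\mid x'$. The case $p\mid b$ is symmetric. Let $a_1$ and $b_1$ collect the primes of the second kind, and put $x'=a_1^2b_1x$ and $z'=a_1b_1^2z$. This gives \eqref{mordell}.
\end{proof}

\begin{lemma}\label{gauss}
Let $F$ be a quadratic polynomial over $k$ with leading coefficient $e/x$, where $e,x\in\OO$ are coprime. Let $\mathcal J$ and $\mathcal I$ be translates of boxes of sizes $J\ge1$ and $\vartheta$. Then
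$$|\{(j,l)\in\OO^2:\ j\in\mathcal J,\ F(j)+l\in\mathcal I\}|\ll\vartheta J+(J+\|x\|)(\vartheta\|x\|)^{-1/2}\;.$$
\end{lemma}

\begin{proof}
Choose a character $\psi$ of $k_S$ for which $\OO$ is self-dual. Majorize $\mathcal J$ and $\mathcal I$ by nonnegative Schwartz--Bruhat functions whose Fourier transforms are $O(J)$ and $O(\vartheta)$, and are supported in boxes of sizes $O(1/J)$ and $O(1/\vartheta)$. Apply Poisson summation in $l$. The zero frequency gives $O(\vartheta J)$.

There are $O(1/\vartheta)$ other frequencies $h$, each with weight $O(\vartheta)$ and with $\|h\|\ll1/\vartheta$. For each of them, apply Poisson summation modulo $x$ to the smoothed sum of $\psi(hF(j))$. This gives $O(1+\|x\|/J)$ quadratic Gauss sums, each with weight $O(J/\|x\|)$ and of modulus at most $(\|x\|\,\|h\|)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unbalanced}]
Let $\kappa>0$ be small and take $\delta=\kappa/2$. Fix $a$, $a_1$ and $b_1$, and put $A_1=\|a_1\|$ and $B_1=\|b_1\|$. The triple $(x,z,y)$ determines $b$, so we count these triples.

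Fix dyadic classes $|x^*|_v\asymp s_v$ and $|z^*|_v\asymp t_v$, and put $s=\prod s_v$ and $t=\prod t_v$. Then $x$ and $z$ lie in boxes of sizes $\asymp sX_0$ and $\asymp tZ_0$, where
$$X_0=\frac{A^{2/3}B^{1/3}}{A_1^2B_1}\;,\qquad Z_0=\frac{A^{1/3}B^{2/3}}{A_1B_1^2}\;.$$
With $y^*=(a_1b_1)^2y/T^3$, equation \eqref{mordell} gives
\begin{equation}\label{near}
|y^{*2}-(a/\tau_1^3)z^{*3}|_v\ll s_v^3\qquad(v\in S)\;.
\end{equation}
For given $z$, this confines $y_v^*$ to two balls of radius
$$\ll\min(s_v^{3/2},\,s_v^3t_v^{-3/2})\le s_v^{9/4}t_v^{-3/4}\;.$$
So $y/(a_1^2x^3)$ lies in $O(1)$ translates of a box of size $\vartheta\asymp(st)^{-3/4}A_1^2B_1/A$. The expected number of triples is
\begin{equation}\label{expected}
stX_0Z_0\,\vartheta\asymp(st)^{1/4}\frac B{A_1B_1^2}\;.
\end{equation}
Summed over the dyadic classes, $b_1$, $a$ and $a_1$, this is $O(AB)$, as required. It remains to justify \eqref{expected} as an upper bound, up to errors that save a power of $Y$.

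Suppose that $st/B_1\le Y^{-\kappa}$. For given $x$ and $z$, the element $y$ lies in $O(Y^\eps)$ classes modulo $a_1^2x^3$. So the number of triples is
$$\ll Y^\eps stX_0Z_0(1+\vartheta)\ll B\,Y^{-\kappa/4+\eps}B_1^{-7/4}\;,$$
and the total contribution of this case is $O(Y^{1-\kappa/4+\eps})$.

Otherwise every $s_v$ and $t_v$, as well as $A_1$, $B_1$ and $\vartheta$, is $Y^{O(\kappa)}$. Fix $x$. Cut the range of $z$ into $Y^{O(\kappa)}$ translates of a box of size $Z_1$, on each of which $z_v^*$ varies by $O(s_v^3)$. By \eqref{near}, the translates containing $y/(a_1^2x^3)$ can be chosen independently of $z$ in each piece.

Put $q=a_1x$. Modulo $q$, the congruence $y^2\equiv a_2b_1^2z^3$ has at most $\|q\|$ solutions $(z,y)$ with $z$ invertible. Lift one of them to a solution $(z_1,y_1)$ modulo $q^3$, and write $z=z_1+qj$. By Hensel's lemma,
$$y\equiv y_1\Bigl(1+\frac{3qj}{2z_1}+\frac{3q^2j^2}{8z_1^2}\Bigr)\pmod{q^3}\;.$$
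Thus $y/(a_1^2x^3)$ is congruent modulo $\OO$ to a quadratic polynomial in $j$ with leading coefficient $e/x$, where $(e,x)=1$.

Apply Lemma \ref{gauss} with $J=Z_1/\|q\|$. Summed over the classes modulo $q$, the pieces and $x$, its first term gives \eqref{expected}. Each of $J$, $\|x\|$ and $\|q\|$ is $Y^{1/3+O(\kappa)}$, so its second term gives $Y^{5/6+O(\kappa)}$ in total. This suffices for small $\kappa$.
\end{proof}

\section{The Dirichlet Series}\label{dir}

We use the Poisson formula in Galois cohomology \cite[\S2]{AO}. Let $\Gamma$ be a finite Galois module with Tate dual $\Gamma^*$, and let $\phi_v$ be functions on $H^1(k_v,\Gamma)$. Suppose that, for almost all $p$, the function $\phi_p$ equals $1$ on unramified classes and $\N p^{-s}$ on ramified ones, where $\Re s>1$. Then
\begin{equation}\label{poisson}
\sum_{x\in H^1(k,\Gamma)}\prod_v\phi_v(x)=\frac{|H^0(k,\Gamma)|}{|H^0(k,\Gamma^*)|}\sum_{\chi\in H^1(k,\Gamma^*)}\prod_v\hat\phi_v(\chi)\;,
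\end{equation}
where $\hat\phi_v(\chi)=|H^0(k_v,\Gamma)|^{-1}\sum_x\phi_v(x)\langle x,\chi\rangle_v$. At a prime $p\nmid|\Gamma|$ where $\Gamma$ is unramified and $\phi_p$ has the stated form, local duality gives $\hat\phi_p(\chi)=0$ for ramified $\chi$. For unramified $\chi$ it gives
\begin{equation}\label{local}
\hat\phi_p(\chi)=1+\lambda_\chi(p)\N p^{-s}\;,
\end{equation}
where $\lambda_\chi(p)=|H^0(k_p,\Gamma^*)|-1$ if $\chi$ is locally trivial, and $\lambda_\chi(p)=-1$ otherwise.

For $K\in\FF(K_2)$ let $V$ be the kernel of the norm $\mathrm{Res}_{K/k}\mu_2\to\mu_2$. This module is self-dual, and $H^1(k,V)$ is the group of $\alpha\in K^*/K^{*2}$ with square norm. Since $S_4=V_4\rtimes S_3$, these classes classify the quartic \'etale algebras $L_\alpha$ together with an isomorphism of the cubic resolvent to $K$. The automorphism group of such a pair is $H^0(k,V)$, and the same holds locally.

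The nontrivial $\alpha$ give the quartic fields with cubic resolvent $K$, each one $|\Aut(K/k)|$ times. We have $\f(L_\alpha)=\f(K)\q(\alpha)$, where $\q(\alpha)^2$ is the norm of the conductor of $K(\sqrt\alpha)/K$. A prime $p\notin S$ divides $\q(\alpha)$ once if $\alpha$ is ramified at $p$, and not at all otherwise.

\begin{definition}
Let $N_K(Q)$ be the number of $\alpha\in H^1(k,V)$ such that $\N\q(\alpha)\le Q$ and $L_\alpha$ satisfies $\Sigma$. Let $Z_K(s)$ be the corresponding Dirichlet series.
\end{definition}

\begin{proposition}\label{series}
We have
$$Z_K(s)=\sum_{\chi\in\Sel(K)}F_\chi(s)\;,\qquad F_\chi(s)=L(s,\chi)H_\chi(s)\;,$$
where $L(s,\chi)$ is the Hecke $L$-function of $K$ attached to $K(\sqrt\chi)/K$, and $L(s,1)=\zeta_K(s)$. For $\sigma=\Re s\ge3/4$, the function $H_\chi$ is holomorphic and $\ll\prod_{p\mid f}(1+\N p^{-\sigma})$. The coefficients of $F_\chi$ are bounded by a constant times those of $\zeta_k(s)^3$.
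\end{proposition}

\begin{proof}
Apply \eqref{poisson} with $\Gamma=V$. The surviving $\chi$ are those unramified outside $S$, and these form $\Sel(K)$. For $p\notin S$ with $p\nmid f$, the number $\lambda_\chi(p)$ is one less than the number of degree one primes of $L_\chi$ above $p$. This is the trace of Frobenius in the representation induced from $\chi$. For $p\mid f$ we have $H^1(k_p,V)=0$, so the factor is $1$. The factors at $S$ are Dirichlet polynomials from a finite set.
\end{proof}

Only $F_1$ can have a pole at $s=1$. Its residue is
$$R(K)=\kappa_k\prod_{v\mid\infty}e_v(K)\prod_pe_p(K)\Bigl(1-\frac1{\N p}\Bigr)\;,$$
where
$$e_v(K)=\frac1{|H^0(k_v,V)|}\sum_{\alpha\in H^1(k_v,V),\ L_\alpha\in\Sigma_v}\frac1{\N\q(\alpha)}\;.$$
For $p\notin S$, we have $e_p(K)=1+3/\N p$ if $p$ splits completely in $K$, and $e_p(K)=1+1/\N p$ if $p$ has two prime factors in $K$. Otherwise $e_p(K)=1$. In particular $R(K)\ll\N\f(K)^\eps$.

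To a pair $(K,\chi)$ we attach the entire function $L_\chi^*(s)$, equal to $L(s,\chi)$ if $\chi\ne1$ and to $\zeta_K(s)/\zeta_k(s)$ if $\chi=1$.

\begin{lemma}\label{zeros}
There is an $\eta>0$ with the following property. Put $z=(\log Y)^{2/\eta}$. Among the pairs $(K,\chi)$ with $Y<\N\f(K)\le2Y$, all but $O(Y^{1/2})$ satisfy
$$\log L^*_\chi(s)=\sum_{\N p\le z}\log L^*_{\chi,p}(s)+O((\log Y)^{-2})\qquad(\sigma\ge1-\eta,\ |\Im s|\le Y)\;,$$
where $L^*_{\chi,p}$ is the Euler factor at $p$. We call these pairs \emph{good}.
\end{lemma}

\begin{proof}
For $\chi\ne1$, the function $L^*_\chi$ belongs to an irreducible monomial representation of dimension $3$, hence to a cuspidal representation of $\mathrm{GL}_3$ over $k$ \cite[\S14]{JPSS}. For $\chi=1$, it belongs to a dihedral cusp form or to two cubic characters. The conductors are $O(Y^2)$, and each cuspidal representation arises from $O(1)$ pairs.

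Thorner and Zaman \cite[Theorem 1.2]{TZ} prove the following. Consider the cuspidal representations of $\mathrm{GL}_j$ over $k$ with analytic conductor at most $Q$ and unitary central character trivial on the positive reals. Their $L$-functions have in total $O((QH^d)^{10^7j^4(1-\sigma)})$ zeros with real part greater than $\sigma$ and height at most $H$. So for small $\eta$, all but $O(Y^{1/2})$ pairs have no zero with $\sigma>1-4\eta$ and $|\Im s|\le3Y$.

For these pairs we argue as in \cite{GS}. The Borel--Carath\'eodory theorem gives $\log L_\chi^*\ll\log Y$ for $\sigma\ge1-3\eta$ and $|\Im s|\le2Y$. Apply Perron's formula, truncated at height $z$, to the terms of $\log L_\chi^*(s)$ of norm at most $z$, and move the contour to real part $-2\eta$. The error is $O(z^{-2\eta}\log Y\log z+z^{-1/3})$. Completing the Euler factors with $\N p\le z$ costs $O(z^{-1/3})$.
\end{proof}

\begin{proposition}\label{error}
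Fix $0<\eps<1$, and suppose that $Q=X/Y\ge\exp((\log X)^\eps)$. Then
$$\sum_{Y<\N\f(K)\le2Y}\Bigl|N_K\Bigl(\frac X{\N\f(K)}\Bigr)-R(K)\frac X{\N\f(K)}\Bigr|\ll\frac X{\log X}\;.$$
\end{proposition}

\begin{proof}
By \eqref{goal} there are $O(Y\log X)$ pairs $(K,\chi)$. For each of them we apply the truncated Perron formula to $F_\chi$. The letters $\eta_i$ denote small positive constants.

The convexity bound gives an error $O(Q^{1-\eta_1}Y^{O(1)})$ for each pair. This is sufficient if $Q\ge Y^{C_0}$, for a large constant $C_0$.

Let $Q<Y^{C_0}$, so that $\log Y\asymp\log X$. A pair that is not good contributes $O(Q\,Y^{1/10})$ trivially, so all such pairs contribute $O(XY^{-1/3})$. For a good pair, Lemma \ref{zeros} and Proposition \ref{series} give
$$L^*_\chi(s)H_\chi(s)\ll\exp\bigl((\log X)^{\eps/2}\bigr)\qquad(\sigma\ge1-\eps\eta/5,\ |\Im s|\le Y)\;.$$
For $\chi=1$ there is also the fixed factor $\zeta_k(s)$. Truncating at height $Q^{\eta_2}\le Y$, we obtain an error $O(Q^{1-\eta_3}\exp((\log X)^{\eps/2}))$. Our assumption on $Q$ makes the sum of these errors $O(X/\log X)$.
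\end{proof}

\section{Final Form of the Asymptotic Formula}

It remains to average the residues. Let $\Gamma$ now be $\Z/3\Z$ twisted by the character of $K_2$, so that $\Gamma^*$ is $\Z/3\Z$ twisted by the character of $E$. The classes $x\in H^1(k,\Gamma)$ classify the cubic \'etale algebras $K_x$ together with an isomorphism of the quadratic resolvent to $K_2$. Each $K\in\FF(K_2)$ comes from exactly two nonzero classes, and $|\Aut(K/k)|$ equals $h_0=|H^0(k,\Gamma)|$. Also $|H^0(k,\Gamma^*)|=3^{\nu-1}$.

\begin{proposition}\label{residues}
For $Y\ge2$,
$$\frac1{h_0}\sum_{Y<\N\f(K)\le2Y}\frac{R(K)}{\N\f(K)}=C\bigl((\log2Y)^\nu-(\log Y)^\nu\bigr)+O\bigl((\log Y)^{\nu-2}\bigr)\;.$$
\end{proposition}

\begin{proof}
Let $z$ be as in Lemma \ref{zeros}, and let $R_z(K)\ll(\log z)^2$ be the product defining $R(K)$, restricted to $v\in S$ and $\N p\le z$. If $(K,1)$ is good, then $R(K)=R_z(K)(1+O((\log Y)^{-2}))$. The other fields contribute $O(Y^{-1/3})$ to the sum. So we may replace $R$ by $R_z$.

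Apply \eqref{poisson} to $\mathcal Z(s)=\sum_xR_z(K_x)\N\f(K_x)^{-s}$. For $\N p>z$ the local transform is \eqref{local}. For $p\notin S$ with $\N p\le z$, the local function has the extra factor $e_p(K_x)(1-1/\N p)=1+O(1/\N p)$. Its mean over the unramified classes is $1-\N p^{-2}$.

It follows that, for these $p$ and $3/4\le\sigma\le2$, the transform at $\psi\in H^1(k,\Gamma^*)$ is $O(1/\N p)$ if $\psi$ is ramified at $p$. If $\psi$ is unramified at $p$, the transform is
$$1+\lambda_\psi(p)\N p^{-s}+O(\N p^{-7/4})\;.$$
Here $\lambda_\psi(p)$ is the coefficient of $\zeta_{K_\psi}/\zeta_k$, where $K_\psi$ is the cubic algebra with resolvent $E$ attached to $\psi$. This quotient is $\zeta_E$ if $\psi=0$, and it is entire otherwise.

Let $\mathfrak r$ be the product of the primes outside $S$ at which $\psi$ ramifies. All of them have norm at most $z$, and there are $O(3^{\omega(\mathfrak r)})$ classes $\psi$ for each $\mathfrak r$. By the convexity bound, the terms with $\psi\ne0$ contribute, for $\sigma\ge1-\eta/8$,
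$$\ll(1+|\Im s|)^{O(1)}\prod_{\N p\le z}\bigl(1+O(\N p^{-1+\eta/4})\bigr)\ll(1+|\Im s|)^{O(1)}\exp\bigl(O(\sqrt{\log Y})\bigr)\;.$$
The term $\psi=0$ is $3^{1-\nu}h_0\kappa_k\,\zeta_E(s)H_z(s)$. The Euler product $H_z$ is bounded for $\sigma\ge3/4$ uniformly in $z$, and $H_z(1)=H_\infty(1)+O(1/z)$.

The truncated Perron formula now evaluates our sum, with an error that saves a power of $Y$. Each field comes from two classes, so we obtain the stated formula with the constant
$$\frac{\kappa_k\kappa_EH_\infty(1)}{2\cdot3^{\nu-1}\,\nu!}\;.$$

Apart from the factors coming from $\zeta_k$ and $\zeta_E$, the local factor of $H_\infty(1)$ at $v$ is
$$\frac1{|H^0(k_v,\Gamma)|}\sum_{x\in H^1(k_v,\Gamma)}\frac{e_v(K_x)}{\N\f(K_x)}\;.$$
This counts the $L\in\Sigma_v$ together with an isomorphism of the quadratic resolvent to $K_2\otimes k_v$. Each such pair is weighted by $1/\N\f(L)$ and by the inverse of its number of automorphisms. The local factor is therefore $m_v$, and the constant is $C$.
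\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Removing the trivial class for each $K$, we have
$$h_0\,M(K_2/k,X)=\sum_{\N\f(K)\le X}N_K\bigl(X/\N\f(K)\bigr)+O\bigl(X(\log X)^{\nu-1}\bigr)\;.$$
Put $X_1=X\exp(-(\log X)^\eps)$. Summing Propositions \ref{error} and \ref{residues} over dyadic ranges, we find that the fields with $\N\f(K)\le X_1$ contribute
$$h_0\,CX(\log X_1)^\nu+O\bigl(X(\log X)^{\nu-1}\log\log X\bigr)\;.$$
There are $O((\log X)^\eps)$ remaining ranges. In each of them, Proposition \ref{series} gives $N_K(Q)\ll|\Sel(K)|\,Q(\log2Q)^2$ with $\log 2Q\ll(\log X)^\eps$. By \eqref{goal}, these ranges contribute $O(X(\log X)^{\nu-1+3\eps})$ in total. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Special Cases}

\subsection{The Case $k=\Q$}

Let $D$ be a fundamental discriminant or $1$, and impose no local conditions. Let $a(p)$ be $2$ if $p$ splits in $E$, and $0$ otherwise. For $p\ge5$ we have $m_p=1+(1+a(p))/p$. We have $m_\infty=1/3$ if $D>0$, and $m_\infty=1/2$ if $D<0$.

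The values of $8e_2(K)$ are the constants $c_2(K)$ of \cite{Coh}, and the local conductors at $3$ are given in \cite{CM}. They yield $m_2=c_2/8$ and $m_3=c_3/9$, where
$$c_2=\begin{cases}15&\text{if }D\equiv1\pmod8,\\29&\text{if }D\equiv5\pmod8,\\18&\text{if }D\equiv4\pmod8,\\16&\text{if }D\equiv0\pmod8,\end{cases}\qquad
c_3=\begin{cases}14&\text{if }3\nmid D,\\18&\text{if }D\equiv3\pmod9,\\24&\text{if }D\equiv6\pmod9.\end{cases}$$

\begin{corollary}
For $D\ne-3$ we have $M(K_2/\Q,X)\sim CX\log X$, where $C$ is given by the conditionally convergent product
$$C=\frac{m_\infty c_2c_3}{1296}\prod_{p\ge5}\Bigl(1+\frac{1+a(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^2\;.$$
For $D=-3$ we have $M(K_2/\Q,X)\sim CX(\log X)^2$, where
$$C=\frac{29}{1944}\prod_{p\ge5}\Bigl(1+\frac3p\Bigr)\Bigl(1-\frac1p\Bigr)^3\;.$$
\end{corollary}

As a check, $D=1$ gives $C\approx0.0364$. So there are about $0.0182\,X^{1/2}\log X$ quartic $A_4$-fields of discriminant at most $X$, in agreement with \cite[Conjecture 10.13]{LS}.

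\subsection{The Hasse Norm Principle}

The next result is a number field counterpart of the question studied in \cite{DNTW}.

\begin{corollary}
Over any number field, the $A_4$-quartic extensions that satisfy the Hasse norm principle have density $1$ when ordered by discriminant.
\end{corollary}

\begin{proof}
The principle holds as soon as some decomposition group contains $V_4$ \cite{Ku}. At an odd prime $p$, the biquadratic extension of $k_p$ contributes $1/(2\N p)$ to $m_p=1+O(1/\N p)$. By Theorem \ref{main}, the fields that avoid this completion at all $p\nmid6$ with $\N p\le z$ have density $\prod(1-1/(2m_p\N p))$. This tends to $0$ as $z\to\infty$.
\end{proof}

\end{document}
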